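\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title[The KMT approximation for martingales]{The Koml\'os--Major--Tusn\'ady approximation for martingales, with applications to Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real martingale can be coupled with a Brownian motion, run at its predictable quadratic variation, as closely as a sum of independent variables. For every $p>2$, the $p$-th moment of the maximal error is bounded by a constant times the sum of the $p$-th moments of the increments. For bounded increments, or under a conditional exponential moment condition, the error is logarithmic. No stationarity or mixing is assumed. This removes the barrier $n^{1/4}$ of the Skorokhod--Strassen embedding and gives the optimal rate in the weak invariance principle for martingales for moments of every order. The results hold in $\R^d$ when the conditional covariances are isotropic. They also hold for non-predictable clocks, which yields the optimal rates at deterministic times for a class of Markov chains.
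\end{abstract}

\section{Introduction}

Let $(X_k)_{k\ge1}$ be centered random variables and $M_k=X_1+\dots+X_k$. A rate in the invariance principle measures how closely the path $(M_k)$ can be made to follow a Brownian motion $W$. For independent summands the answer is classical. In the identically distributed case, Koml\'os, Major and Tusn\'ady \cite{KMT,Major} obtained the error $O(\log n)$ under an exponential moment and $o(n^{1/p})$ under a moment of order $p>2$. Sakhanenko \cite{Sakh84,Sakh85} removed the assumption of identical distribution and proved that, for a suitable coupling,
\begin{equation}\label{sakh}
\E\max_{k\le n}|M_k-W(V_k)|^p\le C_p\sum_{k=1}^n\E|X_k|^p ,
\end{equation}
where $V_k$ is the variance of $M_k$. With $p=2+2\delta$, this gives the rate $n^{-\delta/(3+2\delta)}$ in the weak invariance principle. None of these rates can be improved \cite{Bartfai,Bor,KMT}. Vector versions are due to Einmahl \cite{Einmahl} and Zaitsev \cite{Zaitsev}.

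For dependent variables, Grama, Le Page and Peign\'e \cite{GLP} combine \eqref{sakh} with the blocking scheme of Gou\"ezel \cite{Gouezel}. They obtain an exponent which stays below $1/4$ for all $\delta$, and they point to the best rate under dependence as an unsettled problem. The exponent $1/4$ has been passed for sequences built from independent pieces: functions of i.i.d.\ variables (Berkes, Liu and Wu \cite{BLW}; see also \cite{CDM,CDKM}) and regenerating Markov chains (Merlev\`ede and Rio \cite{MR}).

Martingales have no such structure in general, and it is to martingales that dependent sequences are most often reduced. Here $V_k$ is the predictable quadratic variation, and the basic result is that of Strassen \cite{Strassen}. It uses the Skorokhod embedding and gives, even for bounded increments, an error of order $V_n^{1/4}$ up to logarithms. Kiefer \cite{Kiefer} showed that this is the true error of the embedding. The rates in the weak invariance principle for martingales (Hall and Heyde \cite{HH}, Haeusler \cite{Hae84}, Kubilius \cite{Kub}) match the independent case only for small $\delta$, and they do not go beyond $n^{-1/4}$. Their applications inherit this limit; see \cite[Remark 2.3]{AM}. For the law of the single variable $M_n$, on the other hand, Haeusler \cite{Hae88} obtained the exponent $1/(3+2\delta)$ of the Lyapunov ratio for all $\delta>0$. To our knowledge it was not known whether the whole path can be approximated beyond the exponent $1/4$, even when $|X_k|\le C$ and $V_k=k$.

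The purpose of this paper is to show that the barrier belongs to the embedding and not to martingales. \emph{Inequality \eqref{sakh} holds for every real martingale and every $p>2$, and the logarithmic bound of Koml\'os, Major and Tusn\'ady holds for every real martingale with bounded increments.} The proof does not use the theorems for independent variables, which are recovered as special cases.

The idea is the following. Stop the martingale at step $k$ and continue it by an independent Brownian motion. This gives a path $U_k$, and $U_0$ is a Brownian motion. Given the past, $U_k$ and $U_{k-1}$ differ in law through one increment only, and the first two moments of this increment match. We transform $U_k$ into $U_{k-1}$ by an explicit map: we invert time and subtract the drift that an observer of the inverted path would see. For increments of unit size, this map moves the path by about $1/s$ at distance $s$ from the modified step. The sum of these displacements over $k$ is a logarithm. The resulting Brownian motion depends on the future of the martingale.

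Several ingredients are borrowed. Replacing increments so that the future is always Gaussian is the usual form of Lindeberg's method for martingales, and the same harmonic sum appears in the bounds for the law of $M_n$ in Bolthausen \cite{Bolt} and Dedecker, Merlev\`ede and Rio \cite{DMR}. The map is the innovation transform of filtering theory \cite{LS}, applied to a time-reversal drift in the sense of F\"ollmer \cite{Follmer}. Related drifts were used for Wasserstein bounds in the central limit theorem by Bonis \cite{Bonis} and by Eldan, Mikulincer and Zhai \cite{EMZ}. Other approaches to strong couplings of independent variables are in \cite{Chat,LA}. What is added here is that the replacement is carried out on whole paths, with a displacement that decays in time.

The paper is organized as follows. Section \ref{sec main} contains the main results and Section \ref{sec markov} their applications to Markov walks. The coupling is constructed in Section \ref{sec constr}, and one step of it is estimated in Section \ref{sec aux}. The main theorems are proved in Sections \ref{sec proof1} and \ref{sec proof2}, and their consequences in Section \ref{sec proof3}. The Appendix contains two estimates for Brownian motion.

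We end with some notations. The Euclidean norm is $|\cdot|$, and $\mathbb D=\{2^i:i\in\mathbb Z\}$. Brownian motions are standard, $\R^d$-valued and start at $0$. The letters $c,C$ denote positive constants which may change from line to line and depend only on the parameters named in the statement being proved. We write $\pi$ for the Prokhorov distance on $C([0,1],\R^d)$ with the uniform norm.

\section{Main results}\label{sec main}

Let $(\F_k)_{k\ge0}$ be a filtration on $(\Omega,\F,\PP)$. We take each $\F_k$ to be countably generated; one can always pass to the subfiltration generated by the variables occurring in a given statement. Put $M_k=X_1+\dots+X_k$ and $M_0=0$.

\medskip\noindent\textbf{Condition C1.} \emph{Each $X_k$ is an $\F_k$-measurable, square integrable vector of $\R^d$, and there are real random variables $v_k$ such that}
\[
\E(X_k\mid\F_{k-1})=0,\qquad \E(X_kX_k^{\top}\mid\F_{k-1})=v_k\,\Id .
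\]

For $d=1$ this says only that $M$ is a square integrable martingale. Set $V_k=v_1+\dots+v_k$. The Brownian motion will be read at times $T_k=\theta_1+\dots+\theta_k$, $T_0=0$, of the following kind.

\medskip\noindent\textbf{Condition C2.} \emph{Each $\theta_k$ is $\F_k$-measurable, and for some constant $\kappa>0$,}
\[
\E(\theta_k\mid\F_{k-1})=v_k,\qquad \theta_k\ge\kappa v_k .
\]

The principal case is $T=V$, for which C2 always holds with $\kappa=1$. Other clocks are used in Section \ref{sec markov}.

For $2<p\le q<\infty$, let $\mathcal C_{p,q}$ be the class of functions $\Phi$ on $[0,\infty)$ such that $\Phi(0)=0$ and, on $(0,\infty)$, $\Phi$ is positive, $\Phi(x)/x^p$ is nondecreasing and $\Phi(x)/x^q$ is nonincreasing. Examples are $x^p$ and $\min(x^p,x^q)$. The first main result is the following.

\begin{theorem}\label{th1}
Assume C1 and C2, and let $2<p\le q<\infty$. On an extension of the probability space there is a Brownian motion $W$ such that, for every $\Phi\in\mathcal C_{p,q}$ and every stopping time $\nu$,
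\begin{equation}\label{main1}
\E\,\Phi\Big(\sup_{k\le\nu}|M_k-W(T_k)|\Big)\le C\,\E\sum_{k\le\nu}\Big(\Phi(|X_k|)+\Phi(\sqrt{\theta_k})\Big),
\end{equation}
where $C$ depends only on $d,p,q,\kappa$. If $T=V$, the terms $\Phi(\sqrt{\theta_k})$ can be omitted. In particular, \eqref{sakh} holds for every real martingale and every $p>2$.
\end{theorem}

The second result requires a conditional form of Sakhanenko's exponential condition.

\medskip\noindent\textbf{Condition C3.} \emph{There are constants $A,b>0$ such that, for all $k$,}
\[
\E\big(|X_k|^2e^{|X_k|/b}\mid\F_{k-1}\big)\le Av_k,\qquad \theta_k\le Ab^2 .
\]

For $T=V$, this holds with $A=3d$ if $|X_k|\le b$. It also holds if the conditional exponential moments of the $X_k$ are bounded and the $v_k$ are bounded away from $0$.

\begin{theorem}\label{th2}
Assume C1, C2, C3, and that $T_k\to\infty$ a.s. On an extension of the probability space there is a Brownian motion $W$ such that, for all $t,x\ge0$,
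\begin{equation}\label{main2}
\PP\Big(\max_{k:\,T_k\le t}|M_k-W(T_k)|>Cb\big(\log(2+t/b^2)+x\big)\Big)\le Ce^{-x},
\end{equation}
where $C$ depends only on $d,\kappa,A$. Consequently $M_n-W(T_n)=O(\log T_n)$ a.s.
\end{theorem}

A finite martingale is covered by continuing it with independent bounded steps. We now give three consequences of Theorem \ref{th1}. The first is the functional form of Haeusler's bound \cite{Hae88}.

\begin{corollary}\label{cor1}
Assume C1 and let $\delta>0$. Let $\mathbf M$ be the polygonal line through the points $(V_k,M_k)$, $0\le k\le n$, taken constant after time $V_n$ and restricted to $[0,1]$. Then
\[
\pi(\mathbf M,W)\le C_{d,\delta}\Big(\sum_{k=1}^n\E|X_k|^{2+2\delta}+\E(1-V_n)_+^{1+\delta}\Big)^{1/(3+2\delta)} .
\]
\end{corollary}

Thus, if $v_k=1$ and the $X_k$ are bounded in $L^{2+2\delta}$, the normalized path converges at the rate $n^{-\delta/(3+2\delta)}$ of the independent case, for every $\delta>0$. The next statement is the corresponding form of Strassen's theorem.

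\begin{corollary}\label{cor2}
Assume C1, let $W$ be given by Theorem \ref{th1} with $T=V$, and let $\Phi\in\mathcal C_{p,q}$. Let $(c_k)$ be positive, nondecreasing and predictable. Then $M_n-W(V_n)=o(c_n)$ a.s.\ on the event
\[
\Big\{c_k\to\infty,\quad \sum_k\E\big(\Phi(|X_k|/c_k)\mid\F_{k-1}\big)<\infty\Big\}.
\]
In particular, if the $X_k$ are identically distributed and belong to $L^r$ for some $r>2$, there is a Brownian motion with $M_n-W(V_n)=o(n^{1/r})$ a.s.
\end{corollary}

The last one is a stability estimate for L\'evy's characterization of Brownian motion.

\begin{corollary}\label{cor3}
Let $(M_t)_{0\le t\le1}$ be a c\`adl\`ag process in $\R^d$, with $M_0=0$, such that $M_t$ and $M_tM_t^\top-t\,\Id$ are martingales. For each $p>2$ there is, on an extension of the probability space, a Brownian motion $W$ with
\[
\E\sup_{t\le1}|M_t-W(t)|^p\le C_{d,p}\,\E\sum_{t\le1}|M_t-M_{t-}|^p .
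\]
\end{corollary}

For $d\ge2$, the isotropy in C1 is a real restriction. We do not treat general random covariance matrices, and we do not track the dependence of the constants on $d$.

\section{Applications to Markov walks}\label{sec markov}

For the martingale part of a Markov walk, $V_n-\sigma^2n$ is typically of order $\sqrt n$. Passing from $W(V_n)$ to $W(\sigma^2n)$ would therefore bring back the error $n^{1/4}$. The freedom in Condition C2 avoids this loss.

Let $(\xi_k)_{k\ge0}$ be a Markov chain on a standard Borel space, with transition operator $\mathbf P$. Denote by $\PP_x$ its law when $\xi_0=x$, and let $f$ be a real measurable function.

\medskip\noindent\textbf{Hypothesis M1.} \emph{There are $\mu\in\R$ and a function $g$ such that $\mathbf Pg$ is bounded and $g-\mathbf Pg=f-\mu$.}

\medskip\noindent\textbf{Hypothesis M2.} \emph{There are $\sigma>0$ and a bounded function $\chi$ such that $\chi-\mathbf P\chi=\mathbf P(g^2)-(\mathbf Pg)^2-\sigma^2$.}

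\medskip
The second equation is the Markov version of the secondary martingale decomposition of \cite{KKM}. Following \cite{GLP}, put $\mu_\delta(x)=\sup_{k\ge1}\|f(\xi_k)\|_{L^{2+2\delta}(\PP_x)}$. Given independent standard normal variables $w_i$, write
\[
\Delta_N=\max_{k\le N}\Big|\sum_{i=1}^k\big(f(\xi_i)-\mu-\sigma w_i\big)\Big| .
\]

\begin{theorem}\label{th3}
Assume M1 and M2. In each of the following cases and for each $x$, the $w_i$ can be constructed on an extension of the probability space so that the stated bound holds for all $N\ge1$, with $C$ independent of $x$ and $N$.

a) For $\delta>0$: $\ \E_x\Delta_N^{2+2\delta}\le C(1+\mu_\delta(x))^{2+2\delta}N$.

b) If $\mathbf P(e^{\lambda|f|})$ is bounded for some $\lambda>0$: $\ \PP_x\big(\Delta_N>C(\log N+y)\big)\le Ce^{-y}$ for all $y\ge0$.
\end{theorem}

By Markov's inequality, a) gives
\[
\PP_x\big(N^{-1/2}\Delta_N>N^{-\frac{\delta}{3+2\delta}}\big)\le C(1+\mu_\delta(x))^{2+2\delta}N^{-\frac{\delta}{3+2\delta}} .
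\]
The exponent in \cite{GLP} is $\frac{\alpha}{3+2\alpha}\frac{1+\alpha}{1+2\alpha}$, with $\alpha<\delta$. The hypotheses are different, however. We need no perturbed operators, but we need $\mathbf Pg$ and $\chi$ to be bounded, which excludes in general the stochastic recursions treated there. For regenerating chains and for contracting random iterations, optimal rates of this type are known \cite{MR,CDM}.

\subsection{Example 1 (spectral gap on an algebra)}
Let $\mathcal B$ be a Banach algebra of bounded functions which contains the constants and whose norm dominates the supremum norm. Suppose that $\mathbf P$ acts boundedly on $\mathcal B$ and that $\mathbf P^n$ converges exponentially fast, in operator norm, to a projector $\Pi$ onto the constants. Suppose also that $\mathbf P(f^2)\in\mathcal B$ and $\mathbf P(f\mathcal B)\subset\mathcal B$, which is automatic if $f\in\mathcal B$. Put
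\[
\mu=\Pi\mathbf Pf,\qquad g=f-\mu+\sum_{n\ge0}\mathbf P^n(\mathbf Pf-\mu).
\]
Then M1 holds, and $v=\mathbf P(g^2)-(\mathbf Pg)^2$ belongs to $\mathcal B$. If $\sigma^2=\Pi v$ is positive, M2 holds with $\chi=\sum_{n\ge0}\mathbf P^n(v-\sigma^2)$. Neither irreducibility nor a representation by i.i.d.\ variables is used.

\subsection{Example 2 (isoradial graphs)}
Consider a planar graph all of whose faces are inscribed in circles of radius $\varepsilon\le1/2$, with rhombus half-angles bounded away from $0$ and $\pi/2$ (see \cite{CS}). The edges at a vertex are the complex numbers $z_j=\varepsilon(e^{i\alpha_j}+e^{i\alpha_{j+1}})$. The canonical walk chooses $z_j$ with probability proportional to $t_j=\tan\frac{\alpha_{j+1}-\alpha_j}2$. We have
\[
t_jz_j=-i\varepsilon(e^{i\alpha_{j+1}}-e^{i\alpha_j}),\qquad t_jz_j^2=-i\varepsilon^2(e^{2i\alpha_{j+1}}-e^{2i\alpha_j}),
\]
and both sums over $j$ telescope. So C1 holds in $\R^2$, with $|X_k|\le2\varepsilon$. By Theorem \ref{th2}, while $V_k\le1$ the walk stays within $C\varepsilon(\log(1/\varepsilon)+x)$ of $W(V_k)$, with probability at least $1-Ce^{-x}$. The constant $C$ is absolute, and the graph need not be periodic.

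\section{Construction of the coupling and notations}\label{sec constr}

\subsection{Removing one increment}\label{sec one}
Let $(X,\theta)$ have a law $\mathcal L$ on $\R^d\times(0,\infty)$ such that
\begin{equation}\label{match}
\E\theta<\infty,\qquad \E X=0,\qquad \E XX^\top=(\E\theta)\,\Id .
\end{equation}
Let $B$ be a Brownian motion and $B^\circ$ a standard Brownian bridge on $[0,1]$, with $(X,\theta)$, $B$ and $B^\circ$ independent. Put
\[
Y(s)=X+B(s-\theta),\qquad s\ge\theta .
\]
We shall construct a Brownian motion $B'$ which is close to $Y$.

Fix a Borel function $\tau=\tau(x,\vartheta)\ge2\vartheta$. Writing $\tau$ also for $\tau(X,\theta)$, replace the beginning of the path by a bridge:
\[
\widetilde Y(s)=\frac s\tau\,Y(\tau)+\sqrt\tau\,B^\circ(s/\tau)\quad(s\le\tau),\qquad \widetilde Y(s)=Y(s)\quad(s\ge\tau).
\]
Invert time by setting $Z(u)=u\widetilde Y(1/u)$, $Z(0)=0$. For $0\le u<1/\vartheta$ and $z\in\R^d$, define
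\begin{equation}\label{G}
G_{x,\vartheta}(u,z)=(1-\vartheta u)^{-d/2}\exp\Big(\frac{2\langle x,z\rangle-u|x|^2-\vartheta|z|^2}{2(1-\vartheta u)}\Big).
\end{equation}
With gradients taken in $z$, a direct computation gives
\[
\nabla G_{x,\vartheta}=\frac{x-\vartheta z}{1-\vartheta u}\,G_{x,\vartheta},\qquad \partial_uG_{x,\vartheta}+\tfrac12\Delta G_{x,\vartheta}=0,\qquad G_{x,\vartheta}(0,0)=1 .
\]
In the next two integrals $\tau$ stands for $\tau(x,\vartheta)$:
\begin{align*}
F(u)&=\int G_{x,\vartheta}\big(u\wedge\tau^{-1},Z(u\wedge\tau^{-1})\big)\,\mathcal L(dx,d\vartheta),\\
H(u)&=\int \ind_{\{u\tau\le1\}}\,\nabla G_{x,\vartheta}(u,Z(u))\,\mathcal L(dx,d\vartheta).
\end{align*}
Finally, put $\beta(u)=H(u)/F(u)$ and
\begin{equation}\label{Bprime}
B'(s)=\widetilde Y(s)-s\int_0^{1/s}\beta(u)\,du\quad(s>0),\qquad B'(0)=0 .
\end{equation}
We denote by $\mathbb Q$ the Wiener measure, also used as a symbol of expectation, and we put $\mathcal G_u=\sigma(Z(w):w\le u)$.

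\begin{lemma}\label{lem BM}
On $\mathcal G_u$, the law of $Z$ has density $F(u)$ with respect to $\mathbb Q$. The process $B'$ is a Brownian motion.
\end{lemma}

\begin{proof}
Condition on $(X,\theta)=(x,\vartheta)$. Given its value at time $\tau$, the path $\widetilde Y$ has the same conditional law as a Brownian motion. Its density with respect to $\mathbb Q$ is therefore the ratio of the densities of $N(x,(\tau-\vartheta)\Id)$ and $N(0,\tau\Id)$ at $\widetilde Y(\tau)$. This ratio equals $G_{x,\vartheta}(\tau^{-1},Z(\tau^{-1}))$. Time inversion preserves $\mathbb Q$. Under $\mathbb Q$, the process $G_{x,\vartheta}(u,Z(u))$, $u\le\tau^{-1}$, is a martingale, since $G_{x,\vartheta}$ is space-time harmonic and at most $2^{d/2}e^{2|x||z|}$ there. Hence the conditional density of $Z$ on $\mathcal G_u$ is the integrand of $F(u)$. This proves the first assertion.

By Girsanov's theorem, $Z(u)-\int_0^uh(w)\,dw$ is a Brownian motion in the filtration $\mathcal G_u\vee\sigma(X,\theta)$, where
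\[
h(u)=\ind_{\{u\tau\le1\}}\frac{X-\theta Z(u)}{1-\theta u}.
\]
On $\{u\tau\le1\}$ we have $\theta u\le1/2$ and $Z(u)=uY(1/u)$, so that $\E|h(u)|\le C\,\E(|X|+\sqrt\theta)$. By Bayes' formula, $\E(h(u)\mid\mathcal G_u)=\beta(u)$. It follows that $Z(u)-\int_0^u\beta(w)\,dw$ is a continuous $(\mathcal G_u)$-martingale. Its quadratic variation is $u\,\Id$, so it is a Brownian motion by L\'evy's theorem. The process $B'$ is its time inversion.
\end{proof}

The formulas show that $B'$ is a jointly measurable function of $(\mathcal L,X,\theta,B,B^\circ)$. We denote this function by $\Psi$, defining it arbitrarily where the formulas do not give a continuous path.

\subsection{Removing all the increments}\label{sec all}
Assume C1 and C2. Let $\mathcal L_k$ be the conditional law of $(X_k,\theta_k)$ given $\F_{k-1}$. On $\{v_k>0\}$ it is carried by $\R^d\times(0,\infty)$ and satisfies \eqref{match}. On $\{v_k=0\}$ we have $X_k=0$ and $\theta_k=0$ a.s.

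Fix $n$. Take a Brownian motion $B_n$ and bridges $B^\circ_1,\dots,B^\circ_n$, independent of each other and of $\F_n$. For $k=n,\dots,1$, define
\[
B_{k-1}=\Psi(\mathcal L_k,X_k,\theta_k,B_k,B_k^\circ),
\]
with $B_{k-1}=B_k$ on $\{v_k=0\}$. We claim that
\begin{equation}\label{indep}
B_k\text{ is a Brownian motion independent of }\F_k\vee\sigma(B_1^\circ,\dots,B_k^\circ).
\end{equation}
This is true for $k=n$. Suppose that it is true for $k$, and condition on $\F_{k-1}$ and $B_1^\circ,\dots,B_{k-1}^\circ$. Then $(X_k,\theta_k)$ has law $\mathcal L_k$, and $(X_k,\theta_k)$, $B_k$, $B_k^\circ$ are independent. By Lemma \ref{lem BM}, the conditional law of $B_{k-1}$ is $\mathbb Q$. This proves \eqref{indep} for $k-1$.

By \eqref{indep}, the first $n$ levels of the construction started at $n+1$ have the same law, jointly with $\F_n$, as the construction started at $n$. Each $\F_k$ is generated by one real random variable. Kolmogorov's extension theorem and the transfer theorem \cite[Chapter 6]{Kall} therefore give all the $B_k$ and $B^\circ_k$ on one extension of $\Omega$, with \eqref{indep} valid for every $k$. We set
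\begin{gather*}
W=B_0,\qquad U_k(t)=M_k+B_k(t-T_k)\quad(t\ge T_k),\\
Y_k(s)=X_k+B_k(s-\theta_k)\quad(s\ge\theta_k).
\end{gather*}
Then $U_0=W$ and $U_k(T_k)=M_k$. For $t\ge T_j$,
\begin{equation}\label{tele}
U_j(t)-U_{j-1}(t)=Y_j(s_j)-B_{j-1}(s_j),\qquad\text{where } s_j=t-T_{j-1}.
\end{equation}
In both theorems we shall bound
\[
D_\nu=\sup_{k\le\nu}\,\sup_{t\ge T_k}|U_k(t)-W(t)|\ \ge\ \sup_{k\le\nu}|M_k-W(T_k)| .
\]

\section{Auxiliary results}\label{sec aux}

We estimate $Y-B'$ in the setting of Section \ref{sec one}, for two choices of $\tau$.

\begin{lemma}\label{lem poly}
Let $R\ge1$, $a^2=|X|^2+8R\theta$ and $\tau=a^2$. Put
\[
m(s)=\E\min\big(a^3/s,\ a^2/\sqrt s\big).
\]
There are nonnegative variables $\zeta$ and $\zeta_\ell$, $\ell\in\mathbb D$, which are measurable functions of $(\mathcal L,X,\theta,B,B^\circ)$, such that for $s\ge\theta$ and $\ell\le s<2\ell$,
\[
|Y(s)-B'(s)|\le a\,\zeta\,\ind_{\{s\le a^2\}}+m(\ell)\,\zeta_\ell .
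\]
Moreover $\E(\zeta^{2R}\mid X,\theta)\le C$ and $\E\zeta_\ell^R\le C$, where $C$ depends only on $d$ and $R$.
\end{lemma}

\begin{proof}
We have $|Y(s)-\widetilde Y(s)|\le a\zeta\ind_{\{s\le a^2\}}$ with
\[
\zeta=2+2a^{-1}\sup_{s\le a^2}|B(s)|+\sup|B^\circ| .
\]
The conditional law of $\zeta$ does not depend on $(X,\theta)$ and has all moments. It remains to estimate $\beta$.

Fix $u>0$, $z$ and $(x,\vartheta)$, and write $a^2=|x|^2+8R\vartheta$, $\epsilon=a\sqrt u$, $\eta=|z|/\sqrt u$ and $G=G_{x,\vartheta}(u,z)$. Suppose first that $\epsilon\le1$. Then
\[
|\langle x,z\rangle|\le\epsilon\eta,\quad u|x|^2\le\epsilon^2,\quad \vartheta u\le\frac{\epsilon^2}{8R},\quad \vartheta|z|^2\le\frac{\epsilon^2\eta^2}{8R}.
\]
From \eqref{G} we obtain
\begin{equation}\label{Gbounds}
-1-2\eta-\frac{\eta^2}{8R}\le\log G\le C+2\eta
\end{equation}
and $|\log G-\langle x,z\rangle|\le C\epsilon^2(1+\eta)^2$. Since $|e^y-1-y|\le y^2e^{y_+}$, it follows that
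\[
|G-1-\langle x,z\rangle|\le C\epsilon^2(1+\eta)^4e^{2\eta}.
\]
Also $\frac{x-\vartheta z}{1-\vartheta u}=x-\vartheta z+O(a\epsilon^2(1+\eta))$ and $|\vartheta z|\le a\epsilon\eta$. Multiplying the two expansions gives
\[
\big|\nabla G-x-(xx^\top-\vartheta\,\Id)z\big|\le Ca\epsilon^2e^{3\eta}=Ca^3u\,e^{3\eta}.
\]
If $\epsilon>1$, we use instead
\[
\big|x+(xx^\top-\vartheta\,\Id)z\big|\le a+a^2|z|\le a^2\sqrt u\,(1+\eta).
\]
By \eqref{match}, the integral of $x+(xx^\top-\vartheta\,\Id)z$ with respect to $\mathcal L$ vanishes. Subtracting it from $H(u)$, we get
\begin{equation}\label{betabound}
|\beta(u)|\le C\,m(1/u)\,\gamma(u),\qquad \gamma(u)=\frac{\exp(3|Z(u)|/\sqrt u)}{F(u)} .
\end{equation}

Under $\mathbb Q$, each $Z(w)/\sqrt w$ is a standard normal vector. Apply Jensen's inequality to the integral defining $F(u)$, and then the lower bound in \eqref{Gbounds} at time $u\wedge\tau^{-1}$. This gives
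\[
\mathbb Q\big[F(u)^{2-2R}\big]\le\mathbb Q\Big[\exp\big(2R(1+2|Z(1)|)+|Z(1)|^2/4\big)\Big]\le C .
\]
By Lemma \ref{lem BM} and the Cauchy--Schwarz inequality,
\[
\E\gamma(u)^R=\mathbb Q\big[e^{3R|Z(u)|/\sqrt u}F(u)^{1-R}\big]\le C .
\]
The function $m$ is nonincreasing. So for $\ell\le s<2\ell$, \eqref{Bprime} and \eqref{betabound} give $|\widetilde Y(s)-B'(s)|\le m(\ell)\zeta_\ell$ with $\zeta_\ell=2C\ell\int_0^{1/\ell}\gamma(u)\,du$. Jensen's inequality shows that $\E\zeta_\ell^R\le C$.
\end{proof}

\begin{lemma}\label{lem exp}
Assume that $\theta\le A_1$ and $\E e^{\lambda|X|}\le A_2$ for some $\lambda>0$, and take $\tau=2A_1$. If $s\ge\tau$ and $|Y(r)|\le\lambda r/4$ for all $r\ge s$, then
\[
|Y(s)-B'(s)|\le Cs\int_s^\infty\Big(\frac1r+\frac{|Y(r)|^2}{r^2}\Big)\frac{dr}{r^2},
\]
where $C$ depends only on $d,\lambda,A_1,A_2$.
\end{lemma}

\begin{proof}
Let $\varphi(u,z)=\E\,G_{X,\theta}(u,z)$. For $u\le1/\tau$ we have $\beta(u)=(\nabla\varphi/\varphi)(u,Z(u))$. On the set $0\le u\le1/\tau$, $|z|\le\lambda/4$, the derivatives of $G_{x,\vartheta}$ of order at most three are bounded by $C(1+|x|)^6e^{\lambda|x|/2}$. So those of $\varphi$ are bounded by $C$. On the same set, $\varphi\ge\exp(\E\log G_{X,\theta})\ge c$. By \eqref{match},
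\[
\nabla\varphi(0,0)=\E X=0,\qquad \nabla^2\varphi(0,0)=\E(XX^\top-\theta\,\Id)=0 .
\]
Taylor's formula gives $|\nabla\varphi/\varphi|\le C(u+|z|^2)$ on this set. Insert this in \eqref{Bprime} and substitute $u=1/r$, $Z(u)=Y(r)/r$.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec proof1}

Put $R=q+1$ and perform the construction of Section \ref{sec all} with the function $\tau$ of Lemma \ref{lem poly}. It depends neither on $\Phi$ nor on $\nu$. By monotone convergence we may assume that $\nu$ is bounded. We shall prove \eqref{main1} with $D_\nu$ on the left-hand side.

\subsection{Decomposition by the size of the increments}
Let $a_j,m_j,\zeta_j,\zeta_{j,\ell}$ be the quantities of Lemma \ref{lem poly} at step $j$, set to $0$ on $\{v_j=0\}$. By \eqref{indep},
\begin{equation}\label{zeta}
\E(\zeta_j^{2R}\mid\F_j)\le C,\qquad \E(\zeta_{j,\ell}^R\mid\F_{j-1})\le C .
\end{equation}
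For $\alpha\in\mathbb D$ put
\[
e_j^\alpha=\ind_{\{j\le\nu,\ \alpha\le a_j<2\alpha\}},\qquad \bar e_j^\alpha=\E(e_j^\alpha\mid\F_{j-1}),\qquad \Lambda_\alpha=\E\sum_je_j^\alpha .
\]
Since $\E(a_j^2\mid\F_{j-1})=(d+8R)v_j$, Condition C2 gives
\begin{equation}\label{density}
\bar e_j^\alpha\le C\theta_j/\alpha^2 .
\end{equation}
Let $\psi(y)=\min(y^{-1},y^{-1/2})$. As $\{j\le\nu\}\in\F_{j-1}$, we have on this event
\[
m_j(\ell)\le8\sum_{\alpha\in\mathbb D}\alpha\,\psi(\ell/\alpha^2)\,\bar e_j^\alpha .
\]

For $h>0$, call \emph{$h$-window} a set of the form $\{j\le k:t-T_{j-1}\le h\}$ with $k\le\nu$ and $t\ge T_k$. An $h$-window consists of consecutive indices, and the sum of the $\theta_j$ over it is at most $h$. Define
\[
\Gamma_\alpha'=\max_{J}\sum_{j\in J}e_j^\alpha\zeta_j,\qquad \Gamma_{\alpha,\ell}=\max_{J}\sum_{j\in J}\bar e_j^\alpha\zeta_{j,\ell},
\]
where the first maximum is over $4\alpha^2$-windows and the second is over $2\ell$-windows. Summing \eqref{tele} over $j\le k$ and using Lemma \ref{lem poly}, we obtain
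\begin{equation}\label{decomp}
D_\nu\le8\sum_{\alpha\in\mathbb D}\alpha\Gamma_\alpha,\qquad\text{where }\ \Gamma_\alpha=\Gamma'_\alpha+\sum_{\ell\in\mathbb D}\psi(\ell/\alpha^2)\,\Gamma_{\alpha,\ell}.
\end{equation}
In the next two subsections we show that
\begin{equation}\label{Gamma}
\E\,\Gamma_\alpha^\rho\le C_\rho\Lambda_\alpha\qquad\text{for }2<\rho\le R .
\end{equation}

\subsection{Bound for the drift terms}
By \eqref{density}, the sum of the $\bar e_j^\alpha$ over a $2\ell$-window is at most $C\ell/\alpha^2$. H\"older's inequality gives
\[
\Gamma_{\alpha,\ell}^\rho\le(C\ell/\alpha^2)^{\rho-1}\sum_{j}\bar e_j^\alpha\zeta_{j,\ell}^\rho .
\]
By \eqref{zeta}, the expectation of the last sum is at most $C\Lambda_\alpha$. Minkowski's inequality now yields
\[
\Big\|\sum_{\ell\in\mathbb D}\psi(\ell/\alpha^2)\Gamma_{\alpha,\ell}\Big\|_{L^\rho}\le C\Lambda_\alpha^{1/\rho}\sum_{y\in\mathbb D}\min\big(y^{-1/\rho},\,y^{1/2-1/\rho}\big).
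\]
The series converges because $\rho>2$.

\subsection{Bound for the jump terms}
Put
\[
N_j=1+\sum_{i>j}e_i^\alpha\,\ind_{\{T_{i-1}-T_j\le4\alpha^2\}} .
\]
The indicators are predictable. Among the indices $i\le\nu$ that they select, all but the last satisfy $T_i-T_j\le4\alpha^2$. By \eqref{density}, the sum of the corresponding $\bar e_i^\alpha$ is therefore at most $1+C$. Since $\E(\exp(e_i^\alpha)\mid\F_{i-1})\le\exp(2\bar e_i^\alpha)$, the usual exponential supermartingale gives $\E(e^{N_j}\mid\F_j)\le C$.

Let $J$ be a $4\alpha^2$-window and $N=\sum_{j\in J}e_j^\alpha$. If $N\ge1$, then $N\le N_j$ for the first $j\in J$ with $e_j^\alpha=1$. By H\"older's inequality,
\[
\Big(\sum_{j\in J}e_j^\alpha\zeta_j\Big)^\rho\le N^{\rho-1}\sum_{j\in J}e_j^\alpha\zeta_j^\rho\le\sum_{j\in J}e_j^\alpha\zeta_j^{2\rho}+N^{2\rho-1}.
\]
Hence $(\Gamma'_\alpha)^\rho\le\sum_je_j^\alpha(\zeta_j^{2\rho}+N_j^{2\rho-1})$. Conditioning the $j$-th term on $\F_j$ gives $\E(\Gamma_\alpha')^\rho\le C\Lambda_\alpha$. This completes the proof of \eqref{Gamma}.

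\subsection{Putting the bounds together}
Let $\rho=(p+2)/2$, so that $2<\rho<p\le q<R$, and put
\[
S=\sup_{\alpha\in\mathbb D}\ \alpha\max\big(\Gamma_\alpha^{\rho/p},\Gamma_\alpha^{R/q}\big).
\]
Then $\Gamma_\alpha\le(S/\alpha)^{q/R}$ and $\Gamma_\alpha\le(S/\alpha)^{p/\rho}$. In \eqref{decomp}, use the first bound for $\alpha\le S$ and the second for $\alpha>S$. Both series are geometric, and we get $D_\nu\le CS$.

A function $\Phi\in\mathcal C_{p,q}$ is continuous and increasing, and $\Phi(\alpha y)\le\Phi(\alpha)\max(y^p,y^q)$. Treating the cases $\Gamma_\alpha\le1$ and $\Gamma_\alpha>1$ separately, we find
\[
\Phi(D_\nu)\le C\Phi(S)\le C\sum_{\alpha\in\mathbb D}\Phi(\alpha)\big(\Gamma_\alpha^\rho+\Gamma_\alpha^R\big).
\]
By \eqref{Gamma},
\begin{equation}\label{Dbound}
\E\Phi(D_\nu)\le C\sum_{\alpha\in\mathbb D}\Phi(\alpha)\Lambda_\alpha\le C\,\E\sum_{j\le\nu}\Phi(a_j).
\end{equation}
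Since $\Phi(a_j)\le C(\Phi(|X_j|)+\Phi(\sqrt{\theta_j}))$, this proves \eqref{main1}.

Finally, $\E(|X_j|^2\ind_{\{|X_j|^2\ge v_j/2\}}\mid\F_{j-1})\ge v_j/2$, and $\Phi(x)/x^2$ is nondecreasing. Therefore
\begin{equation}\label{vX}
\Phi(\sqrt{v_j})\le C\,\Phi(\sqrt{v_j/2})\le C\,\E(\Phi(|X_j|)\mid\F_{j-1}),
\end{equation}
which gives the assertion for $T=V$. \qed

\section{Proof of Theorem \ref{th2}}\label{sec proof2}

\subsection{Reduction to steps of unit size}
By scaling we may take $b=1$. Put $\nu_0=0$ and $\nu_i=\min\{k:T_k\ge T_{\nu_{i-1}}+1\}$. Over the $i$-th block, $T$ increases by an amount between $1$ and $A_1=1+A$, and $V$ increases by at most $A_1/\kappa$. By C3, $\exp(\langle z,M_k\rangle-AV_k/2)$ is a supermartingale for each unit vector $z$. Apply the maximal inequality with $z$ ranging over the coordinate vectors and their opposites. For
\[
X_i^*=\max_{\nu_{i-1}\le k\le\nu_i}|M_k-M_{\nu_{i-1}}|\quad\text{and}\quad\lambda=\frac1{2\sqrt d},
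\]
this gives $\E(e^{\lambda X_i^*}\mid\F_{\nu_{i-1}})\le A_2$, where $A_2$ depends only on $d,\kappa,A$. By optional stopping, the sequence $(M_{\nu_i},T_{\nu_i},\F_{\nu_i})$ satisfies C1 and C2.

We apply the construction of Section \ref{sec all} to this sequence, with $\tau=2A_1$. Until Section \ref{sec end}, the notations refer to it. Thus
\begin{equation}\label{unit}
1\le\theta_j\le A_1,\qquad \E(e^{\lambda|X_j|}\mid\F_{j-1})\le A_2 .
\end{equation}
Fix $n\ge1$ and $x\ge0$, and put $L=\log(3n)+x$. We shall prove that
\begin{equation}\label{goal}
\PP(D_n>CL)\le Ce^{-L}.
\end{equation}

\subsection{The good event}
By \eqref{unit}, Lemma \ref{lem app}\,a) and a union bound, outside an event of probability $Ce^{-L}$ we have
\begin{equation}\label{E1}
|X_j|\le CL,\qquad |B_j(r)|^2\le C(1+r)\big(L+\log(1+r)\big)\qquad(j\le n,\ r\ge0).
\end{equation}
This implies
\begin{equation}\label{crude}
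|Y_j(r)|^2\le Cr(L+\log r)\qquad(j\le n,\ r\ge A_1L).
\end{equation}
Choose a constant $K\ge2A_1$ so large that \eqref{crude} implies $|Y_j(r)|\le\lambda r/4$ for $r\ge KL$. By \eqref{unit}, the sum of $[KL]$ consecutive $|X_j|$ has an exponential moment of order $\lambda$ at most $A_2^{KL}$. So, outside a further event of probability $Ce^{-L}$,
\begin{equation}\label{E2}
|M_k-M_i|\le CL\qquad(0\le i\le k\le n,\ k-i\le KL).
\end{equation}
Put $\omega_t(r)=\sup\{|W(s)-W(t)|:s\ge0,\ |s-t|\le r\}$. By Lemma \ref{lem app}\,b), outside a third event of probability $Ce^{-L}$,
\begin{equation}\label{E3}
\int_1^n\omega_t(r)^2\,\frac{dr}{r^2}\le CL\qquad(0\le t\le(A_1+1)n).
\end{equation}
We show that \eqref{E1}--\eqref{E3} imply $D_n\le CL$.

\subsection{A self-improving bound}
Fix $k\le n$ and $t\ge T_k$. The numbers $s_j=t-T_{j-1}$, $j\le k$, are decreasing in $j$ and satisfy $s_j\ge k-j+1$. Let $i$ be the largest $j\le k$ with $s_j\ge KL$, and let $i=0$ if there is none. If $i<k$, then $k-i\le t-T_i<KL$. So in all cases, by \eqref{E1} and \eqref{E2},
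\[
|U_k(t)-U_i(t)|\le CL .
\]
For $j\le i$ we use \eqref{tele} and Lemma \ref{lem exp}. At most $\min(r,n)$ indices satisfy $s_j\le r$, so $\sum_{j:\,s_j\le r}s_j/r^2\le\min(1,n/r)$. Exchanging the sum and the integral gives
\begin{equation}\label{integral}
|U_i(t)-W(t)|\le C\int_{KL}^\infty\min\Big(1,\frac nr\Big)\Big(\frac1r+\frac{y(r)^2}{r^2}\Big)dr,
\end{equation}
where $y(r)=\max\{|Y_j(r)|:j\le i,\ s_j\le r\}$, and $y(r)=0$ if there is no such $j$.

The term $1/r$ contributes at most $CL$. By \eqref{crude}, so does the range $r\ge n$. The range $r<n$ contributes at most $CL\log n$, again by \eqref{crude}. In particular $D_n$ is finite.

To improve the last estimate, we compare the paths $Y_j$ with the single Brownian motion $W$. We may assume that $t\le(A_1+1)n$, since otherwise all the $s_j$ exceed $n$. We have
\[
Y_j(r)=U_j(T_{j-1}+r)-U_{j-1}(T_{j-1}).
\]
If $s_j\le r$, both arguments lie in $[t-r,t+r]$. Hence
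\begin{equation}\label{fine}
y(r)\le2D_n+2\omega_t(r).
\end{equation}
Let $h\ge KL$. In the range $r<n$ of \eqref{integral}, use \eqref{crude} for $r\le h$, and \eqref{fine} together with \eqref{E3} for $r>h$. Taking the supremum over $k$ and $t$, we get
\[
D_n\le C_1L+C_1L\log(h/L)+C_1D_n^2/h
\]
for some constant $C_1$. With $h=KL+2C_1D_n$, this gives
\[
D_n/L\le2C_1+2C_1\log\big(K+2C_1D_n/L\big).
\]
Since $D_n$ is finite, $D_n/L$ is bounded by a constant. This proves \eqref{goal}.

\subsection{Return to the original martingale}\label{sec end}
Let $t\ge0$ and $n=[t]+1$. If $T_k\le t$, then $\nu_{i-1}\le k<\nu_i$ for some $i\le n$, and $T_k-T_{\nu_{i-1}}<1$. Therefore
\[
|M_k-W(T_k)|\le\max_{i\le n}X_i^*+D_n+\sup_{s,s'\le n,\ |s-s'|\le1}|W(s)-W(s')| .
\]
By a union bound, the first and third terms exceed $CL$ with probability at most $Ce^{-L}$. Together with \eqref{goal}, this proves \eqref{main2}. The almost sure bound follows from the Borel--Cantelli lemma with $t=2^j$ and $x=j$. \qed

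\section{Proofs of the corollaries and of Theorem \ref{th3}}\label{sec proof3}

\subsection{Proof of Corollary \ref{cor1}}
Use the coupling of Section \ref{sec proof1} with $T=V$ and $p=q=2+2\delta$. For $V_{k-1}\le t\le V_k$,
\[
|\mathbf M(t)-W(t)|\le|X_k|+\sup_{s\le v_k}|B_{k-1}(s)|+D_n .
\]
For $V_n\le t\le1$, the difference is at most $\sup_{s\le1-V_n}|B_n(s)|+D_n$. By \eqref{indep}, the $p$-th moments of the two suprema are $C\,\E v_k^{p/2}$ and $C\,\E(1-V_n)_+^{p/2}$. With \eqref{Dbound} and \eqref{vX}, we obtain
\[
\E\sup_{t\le1}|\mathbf M(t)-W(t)|^p\le C\Big(\sum_{k\le n}\E|X_k|^p+\E(1-V_n)_+^{p/2}\Big).
\]
By Markov's inequality, $\pi(\mathbf M,W)^{p+1}$ is at most the left-hand side. \qed

\subsection{Proof of Corollary \ref{cor2}}
Let $A_k$ be the $k$-th partial sum of the series in the statement, and fix $K>0$. For $i\ge0$, let $\nu_i$ be the supremum of the $k$ with $c_k\le2^i$ and $A_k\le K$, and let $\nu_i=0$ if there is none. These are stopping times, since $(c_k)$ and $(A_k)$ are predictable and nondecreasing. Apply Theorem \ref{th1} to the functions $\Phi(2^{-i}\,\cdot)$ and sum over $i$. Since $\sum_{i:\,2^i\ge c}\Phi(2^{-i}x)\le C\Phi(x/c)$, we get
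\[
\sum_{i\ge0}\E\,\Phi\Big(2^{-i}\sup_{k\le\nu_i}|M_k-W(V_k)|\Big)\le C\,\E\sum_k\ind_{\{A_k\le K\}}\Phi(|X_k|/c_k)\le CK .
\]
Hence $\sup_{k\le\nu_i}|M_k-W(V_k)|=o(2^i)$ a.s. On $\{A_\infty\le K\}$ we have $n\le\nu_i$ whenever $c_n\le2^i$. Letting $K\to\infty$ proves the first assertion.

For the second, take $2<p<r<q$, $\Phi(x)=\min(x^p,x^q)$ and $c_k=k^{1/r}$, and note that $\sum_k\Phi(x/c_k)\le Cx^r$. \qed

\subsection{Proof of Corollary \ref{cor3}}
Let $J=\E\sum_{t\le1}|M_t-M_{t-}|^p$. If $J=0$, L\'evy's theorem applies, so assume that $0<J<\infty$. We use the Burkholder--Rosenthal inequality (see \cite{LLP}): a real square integrable martingale $N$ with $N_0=0$ satisfies
\[
\E\sup_t|N_t|^p\le C_p\Big(\E\langle N\rangle_\infty^{p/2}+\E\sum_t|N_t-N_{t-}|^p\Big).
\]
Applied to each coordinate on each interval $[\frac{k-1}n,\frac kn]$, it gives
\[
\sum_{k=1}^n\E\sup_{(k-1)/n\le t\le k/n}|M_t-M_{(k-1)/n}|^p\le C(n^{1-p/2}+J).
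\]
The same sum for a Brownian motion is $Cn^{1-p/2}$. Choose $n$ with $n^{1-p/2}\le J$, and apply Theorem \ref{th1} to $(M_{k/n})_{k\le n}$, for which $V_k=k/n$. \qed

\subsection{Proof of Theorem \ref{th3}}
Put
\[
M_k=\sum_{i=1}^k\big(g(\xi_i)-\mathbf Pg(\xi_{i-1})\big),\qquad T_k=\sigma^2k+\chi(\xi_0)-\chi(\xi_k).
\]
Then $M$ is a martingale. By M1, it differs from $\sum_{i\le k}(f(\xi_i)-\mu)$ by at most $2\|\mathbf Pg\|_\infty$, and its increments are bounded by $|f(\xi_i)|+C$. By M2, $M_k^2-T_k$ is a martingale.

Fix an integer $h\ge1$ with $h\sigma^2\ge4\|\chi\|_\infty$. The increments of $(T_{hk})_k$ lie between $h\sigma^2/2$ and $3h\sigma^2/2$, and so do their conditional expectations. Thus $(M_{hk},T_{hk})_k$ satisfies C1, and C2 with $\kappa=1/3$. In case b), its increments have bounded conditional exponential moments, so C3 holds with $b=2/\lambda$ and some $A$ independent of $x$.

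Let $W$ be given by Theorem \ref{th1} with $p=q=2+2\delta$ in case a), and by Theorem \ref{th2} in case b). Put $w_i=\sigma^{-1}\big(W(\sigma^2i)-W(\sigma^2(i-1))\big)$. Since $|T_k-\sigma^2k|\le2\|\chi\|_\infty$,
\[
\Delta_N\le\max_{hk\le N}|M_{hk}-W(T_{hk})|+h\max_{i\le N}|f(\xi_i)|+C+\sup_{s,s'\le CN,\ |s-s'|\le C}|W(s)-W(s')| .
\]
The first term is bounded by the theorem just applied. The second and the last are controlled by maxima of $O(N)$ variables. These variables have $L^p$ norms at most $C(1+\mu_\delta(x))$ in case a), and bounded exponential moments in case b). Both assertions follow. \qed

\section{Appendix}

\begin{lemma}\label{lem app}
Let $W$ be a Brownian motion in $\R^d$, let $L\ge1$, and define $\omega_t(r)$ as in Section \ref{sec proof2}. There is a constant $C$, depending only on $d$, such that each of the following holds with probability at least $1-Ce^{-2L}$.

a) $|W(r)|^2\le C(1+r)(L+\log(1+r))$ for all $r\ge0$.

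b) For given $t_0\ge0$ and $1\le n\le e^L$: $\ \int_1^n\omega_t(r)^2r^{-2}dr\le CL$ for all $t\in[t_0,t_0+1]$.
\end{lemma}

\begin{proof}
a) The probability that $\sup_{r\le2^i}|W(r)|^2>C2^i(L+i)$ is at most $Ce^{-2L-i}$. Sum over $i\ge0$.

b) For $r\ge1$ we have $\omega_t(r)\le2\omega_{t_0}(2r)$. So the integral is at most $C\sum_{i\le I}2^{-i}\omega_{t_0}(2^i)^2$, where $I=[\log_2n]+2$. Let $\eta_0$ be the oscillation of $W$ on $\{s\ge0:|s-t_0|\le1\}$. For $j\ge1$, let $2^{j/2}\eta_j$ be the sum of its oscillations on the at most two intervals which form $\{s\ge0:2^{j-1}\le|s-t_0|\le2^j\}$. The $\eta_j$ are independent, and $\E e^{c\eta_j^2}\le2$. Since $\omega_{t_0}(2^i)\le\sum_{j\le i}2^{j/2}\eta_j$, the Cauchy--Schwarz inequality gives
\[
\sum_{i\le I}2^{-i}\omega_{t_0}(2^i)^2\le C\sum_{i\le I}\sum_{j\le i}2^{-(i-j)/2}\eta_j^2\le C\sum_{j\le I}\eta_j^2 .
\]
Finally, $\PP(\sum_{j\le I}\eta_j^2>3L/c)\le2^{I+1}e^{-3L}\le8e^{-2L}$.
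\end{proof}

\end{document}
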